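# Siu's analyticity theorem for positive plurisubharmonic currents on compact complex manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a positive current with $dd^cT\ge0$ on an arbitrary compact complex manifold. We prove that the upper level sets of its Lelong numbers are analytic and that $T$ has a Siu decomposition. This removes the Kähler hypothesis from a theorem of Dinh, Nguyen and Nguyên, in every dimension and bidimension.

## 1. Introduction

A current $T$ is *plurisubharmonic* (psh) if $dd^cT\ge0$. A positive psh current has a Lelong number $\nu(T,x)$ at every point. Put $E_c(T)=\{x:\nu(T,x)\ge c\}$.

**Previous results.** Siu [Si] proved that $E_c(T)$ is analytic for $c>0$ when $T$ is closed. Dinh and Lawrence [DL] treated positive psh currents for which some $E_c(T)$ is dense in the support. Chiose and Toma [CT] decomposed positive $dd^c$-closed $(1,1)$-currents on compact surfaces into curves and a part charging no curve.

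To my knowledge, the best result is that of Dinh, Nguyen and Nguyên [DNN]: Siu's theorem and Siu's decomposition hold for positive $dd^c$-closed currents on compact **Kähler** manifolds. Their proof uses Vigny's transform [V], Tosatti's duality between the pseudoeffective and movable cones [T], and tangent currents. The Kähler hypothesis enters in all three.

**New results.**

**Theorem A.** *Let $X$ be any compact complex manifold, and let $T$ be a positive psh current of bidimension $(q,q)$ on $X$.*

1. *For every $c>0$, the set $E_c(T)$ is analytic of dimension at most $q$.*
2. *We have $T=\sum_i\lambda_i[V_i]+T_0$, where the $V_i$ are at most countably many irreducible analytic sets of dimension $q$ and $\lambda_i>0$. The current $T_0$ is positive, $dd^cT_0=dd^cT$, and $E_c(T_0)$ is analytic of dimension at most $q-1$ for every $c>0$.*

In fact only the set on which Lelong numbers are observed needs to be compact.

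**Theorem B.** *Let $T$ be a positive psh current on any complex manifold $X$, and let $A\subset X$ be a compact analytic set. Then $A\cap E_c(T)$ is analytic for every $c>0$.*

**Corollary C.** *In Theorem A, if $T$ is carried by a Borel set of $\sigma$-finite $2q$-dimensional Hausdorff measure, then $T=\sum\lambda_i[V_i]$.*

These results are global. Section 7 gives a positive $dd^c$-closed current near $0\in\mathbb C^2$ for which the germ of $E_1(T)$ lies in no proper analytic germ.

**Method.** We encode Lelong numbers in a 1-form on $Y\times\mathbb D^*$, called a *profile*. It is a non-Kähler substitute for the Lelong–Skoda transform of [V]. Profiles admit an analogue of Kiselman's attenuation of singularities [K], although they have no psh potential (§3).

A maximum principle finds an analytic set of top dimension in a level set (§4). We remove this set from the profile, using a chain of ideals whose length is bounded by Lech's inequality (§5). A double induction concludes (§6). As in [DNN], the induction on dimension passes through an exceptional divisor.

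## 2. Preliminaries

We use $dd^c=\frac i\pi\partial\bar\partial$ and $\beta=\frac12dd^c|z|^2$. The unit disc is $\mathbb D$, and $\dim_H$ is Hausdorff dimension, with $\dim_H\emptyset=-\infty$. For an ideal $\mathfrak a$ with local generators $g_j$, we write $|\mathfrak a|=(\sum|g_j|^2)^{1/2}$. The letter $C$ denotes constants that may change.

We freely use resolution of singularities, the direct image theorems of Remmert and Grauert, and the Łojasiewicz inequality. We also use the following facts. In the first two, $T$ is positive psh of bidimension $(q,q)$.

**(F1)** The quantity $\nu(T,x,r)=r^{-2q}\int_{B(x,r)}T\wedge\beta^q$ is nondecreasing in $r$ [Sk]. Its limit $\nu(T,x)$ is independent of coordinates [AB]. By the density theorems [M, Ch. 6], $T$ has no mass on $\mathcal H^{2q}$-null sets, and its trace measure locally dominates a positive multiple of $\mathcal H^{2q}|_{E_c(T)}$.

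**(F2)** If $V$ is irreducible analytic of dimension $q$, then $\mathbf 1_VT=h[V]$ with $h$ weakly psh [B, Thm. 4.10]. Thus $h$ is constant if $V$ is compact.

**(F3)** Let $\mathfrak a$ be an ideal sheaf of finite colength $\ell$ on a ball $B\subset\mathbb C^p$. It has a psh Green function $G$, which tends to $0$ at $\partial B$ and equals $\log|\mathfrak a|+O(1)$ locally. The mass $\int_B(dd^cG)^p$ is the total Samuel multiplicity $e(\mathfrak a)$ [RS, D]. Lech's inequality says $e(\mathfrak a)\le p!\,\ell$ [L].

**(F4)** For bounded psh functions $u_j$ on $B$ with zero boundary values and finite Monge–Ampère mass, $\int dd^cu_1\wedge\dots\wedge dd^cu_p\le\prod_j\big(\int(dd^cu_j)^p\big)^{1/p}$ [C, Cor. 5.6].

**(F5)** If $K\subset\mathbb C^n$ and $\mathcal H^{2k+1}(K)=0$, every point lies on an affine subspace $L$ of complex codimension $k$ with $\mathcal H^1(K\cap L)=0$ [Sh]. If $K$ is closed, every point is therefore the centre of a *box for $K$*. By this we mean a product of balls $\Delta\times\Omega\subset\mathbb C^k\times\mathbb C^{n-k}$, in suitable linear coordinates, with $K\cap(\bar\Delta\times\partial\Omega)=\emptyset$. For $k=n$, $\Omega$ is a point.

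### Weighted Lelong numbers

We need a version of Demailly's generalized Lelong numbers. Let $T$ be positive psh of bidimension $(q,q)$, with $q\ge1$. For smooth $u$ put
$$M_T(u)=T\wedge(dd^cu)^q-u\,dd^cT\wedge(dd^cu)^{q-1}.$$
This measure is positive if $u$ is psh and either $u\le0$ or $dd^cT=0$. If $u-v$ has compact support, then
$$\int\big(M_T(u)-M_T(v)\big)=0.\tag{2.1}$$
To see this, test $dd^cT$ on $u(dd^cu)^{q-1}-v(dd^cv)^{q-1}$. Positivity is not needed here.

A *weight* with compact pole set $P$ is a function $\varphi$ that is smooth off $P$, psh near $P$, and tends to $-\infty$ at $P$. Let $U$ be a relatively compact neighbourhood of $P$, and let $\tilde\varphi$ be smooth and equal to $\varphi$ off a compact subset of $U$. Put
$$\nu(T,\varphi)=\int_UM_T(\tilde\varphi)-\int_{U\setminus P}M_T(\varphi).\tag{2.2}$$
By (2.1), this is independent of $U$ and $\tilde\varphi$. We may take for $\tilde\varphi$ a regularized maximum of $\varphi$ and a very negative constant. This shows that the second integral converges, and that the first decreases to $\nu(T,\varphi)\ge0$ as $U$ shrinks to $P$.

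It also shows that $\int_Udd^cT\wedge(dd^c\tilde\varphi)^{q-1}\to0$, so adding a constant to $\varphi$ does not change $\nu(T,\varphi)$. For weights with the same pole set,
$$\varphi\le\psi+O(1)\quad\Longrightarrow\quad\nu(T,\varphi)\ge\nu(T,\psi).\tag{2.3}$$
Indeed, for large $C$, a regularized maximum of $\varphi$ and $(1-\varepsilon)\psi-C$ equals $\varphi$ near $\partial U$ and equals $(1-\varepsilon)\psi-C$ near $P$.

Finally, $\nu(T,\varphi)=\nu(T,x)$ for $\varphi=\log|z-x|$. Take $U=B(x,r)$ with generic $r$, and let $\tilde\varphi$ approach $\log r+\frac12(|z-x|^2/r^2-1)$ on $U$. The first integral in (2.2) is then $\nu(T,x,r)$ plus a term comparable to $|\log r|\,\nu(dd^cT,x,r)$. This term is bounded, so $\nu(dd^cT,x)=0$. The Lelong–Jensen formula for $dd^cT$ then bounds it by $C\int_{U\setminus\{x\}}M_T(\varphi)$, which tends to $0$.

For an ideal of finite colength, write $\nu(T,\mathfrak a)=\nu(T,\log|\mathfrak a|)$.

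**Lemma 2.1.** *Let $B\subset\mathbb C^p$ be a ball, $p\ge2$. Let $\gamma_j$ be smooth real 1-forms with compact support in $B$, and suppose that $T_j=\Lambda\beta+(d\gamma_j)^{1,1}\ge0$. The $T_j$ have bounded mass. For every weak limit $T$ and every ideal $\mathfrak a$ of finite colength $\ell$,*
$$\nu(T,\mathfrak a)\le C(B)\,\Lambda\,\ell^{1-1/p}.$$

*Proof.* By Stokes' theorem, $\int T_j\wedge\beta^{p-1}$ is independent of $j$.

Near each zero of $\mathfrak a$, replace the Green function $G$ by $\max(G,\frac12\log|\mathfrak a|-C)$ with $C$ large. Much closer to that zero, take a regularized maximum with a constant. We obtain a bounded psh function $u$ of total Monge–Ampère mass $e(\mathfrak a)$. On a neighbourhood $U$ of the zeros, $u$ is a smoothing of $\frac12\log|\mathfrak a|-C$ as in (2.2). Hence
$$2^{1-p}\nu(T,\mathfrak a)\le\int_UT\wedge(dd^cu)^{p-1}\le\sup_j\int_BT_j\wedge(dd^cu)^{p-1}=\Lambda\int_B\beta\wedge(dd^cu)^{p-1}.$$
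Now apply (F4) and Lech's inequality. ∎

## 3. Profiles

Let $Y$ be a complex manifold with a Hermitian form $\omega$. Write $w=e^{t+i\theta}$ with $t\le0$.

**Definition.** A *profile* on $Y$ is a smooth real 1-form
$$\sigma=\tfrac1{2\pi}\big(m(x,t)\,d\theta+s(x,t)\big)$$
on $Y\times(\bar{\mathbb D}\setminus\{0\})$, where $s(\cdot,t)$ is a 1-form on $Y$. We require that, locally uniformly on $Y$ and for some $C,M>0$,
$$\Theta:=(d\sigma)^{1,1}\ge-C\omega,\qquad m\ge0,\qquad|dm|\le Ce^{-Mt}.\tag{3.1}$$
Here $dm$ is the differential in $(x,t)$. We call $m$ the *density*. It is nondecreasing in $t$. The upper semicontinuous function $f(x)=\lim_{t\to-\infty}m(x,t)$ is the *Lelong function* of $\sigma$.

Let $\xi$ be a tangent vector with $Y$-component $v$, and put $\zeta=(dt(\xi),d\theta(\xi))\in\mathbb R^2$. Then
$$2\pi\,d\sigma(\xi,J\xi)=m_t|\zeta|^2+\zeta\cdot(P+R)+A,\tag{3.2}$$
where
$$P=(d_xm(v),-d_xm(Jv)),\qquad R=(s_t(Jv),s_t(v)),\qquad A=d_xs(v,Jv).$$

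### 3.1 Operations

Profiles pull back under holomorphic maps. If $\phi\ge0$ is pluriharmonic, then $\sigma+\phi\,d^ct-t\,d^c\phi$ is a profile with the same $\Theta$ and with density $m+\phi$.

For $\delta>0$, fix a smooth convex function $F=F_\delta$ that vanishes exactly on $(-\infty,\delta]$ and satisfies $0\le F'\le1$ and $F(u)\ge u-2\delta$.

**Lemma 3.1 (cutting at $\delta$).** *The data $\tilde m=F(m)$ and $\tilde s=\int_0^tF'(m)s_t\,dt$ define a profile.*

*Proof.* Only the first condition of (3.1) needs proof. Put $\hat A=A+C|v|^2$, with $C$ so large that (3.2) is nonnegative when $A$ is replaced by $\hat A$. Then
$$P\cdot R\le\tfrac14|P+R|^2\le m_t\hat A.$$
For the new form, $\tilde m_t=F'm_t$, $\tilde P=F'P$ and $\tilde R=F'R$. Since $(d_xm\wedge s_t)(v,Jv)=P\cdot R$, we also have $\tilde A_t=F'A_t+F''P\cdot R$. Therefore
$$\partial_t\big(\tilde A-F'(m)\hat A\big)=F''(m)\,(P\cdot R-m_t\hat A)\le0.$$
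So $\tilde A-F'(m)\hat A$ is at least its value at $t=0$, which is at least $-C'|v|^2$. Now use (3.2). ∎

We call a profile *regular off* a closed set $K$ if, near each point outside $K$ and for $t\ll0$, we have $m=0$ and $s_t=0$. It then extends smoothly to $(Y\times\mathbb D)\setminus(K\times\{0\})$. The profile cut at $\delta$ is regular off $\{f\ge\delta\}$.

Next fix a smooth convex function $h$ with $h=0$ on $(-\infty,-1]$ and $h(u)=u$ for $u\ge1$.

**Lemma 3.2 (flooring at $\psi$).** *Let $\psi\le-1$ be smooth on an open subset of $Y$, with $dd^c\psi\ge-C\omega$ and $|d\psi|\le Ce^{-\psi}$. Put $\tau=\psi+h(t-\psi)$. Then*
$$\sigma^\psi=m(x,\tau)\,d^c\tau+\tfrac1{2\pi}s(x,\tau)$$
*is a profile there, with constants depending only on those of $\sigma$ and $\psi$ and on a bound for $m$. It equals $\sigma$ for $t\ge\psi+1$. For $t\le\psi-1$ it is independent of $w$ and has density zero.*

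*Proof.* The form $d\sigma^\psi$ is obtained from $d\sigma$ by substituting $(\tau,d\tau,d^c\tau)$ for $(t,dt,d^ct)$ and adding $m\,dd^c\tau$. In (3.2) the substitution changes only the base point and $\zeta$. Moreover $dd^c\tau\ge(1-h')dd^c\psi\ge-C\omega$.

The new density is $m(x,\tau)h'(t-\psi)$. It satisfies the derivative bound because $\tau\ge t$, and because $|d\psi|\le Ce^{-t}$ where $|t-\psi|\le1$. ∎

For the constant floors $\psi=-j$, the forms $\sigma^{-j}$ are smooth on $Y\times\mathbb D$, and
$$\Theta_j:=(d\sigma^{-j})^{1,1}\ge-C\omega.$$
If $\sigma$ is regular off $K$, then $\sigma^{-j}=\sigma$ for large $j$ on each compact set disjoint from $K\times\{0\}$.

### 3.2 From currents to profiles

Let $i:N\to\mathcal X$ be a proper surjective holomorphic map from a manifold to a complex space. Let $T$ be a real current of bidimension $(q,q)$ on $N$, with $q\ge1$. We consider two cases.

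* **(a)** The map $i$ is the identity and $T$ is positive psh.
* **(b)** The current $T$ is $dd^c$-closed of bidegree $(1,1)$. Locally on $\mathcal X$, we have $T+C\,dd^c|z\circ i|^2\ge0$, where $z$ is a local embedding into affine space.

In case (b), for $e\in\mathcal X$, let $\nu(T,e)$ be the Lelong number at $z(e)$ of the direct image of this positive current. It is independent of $C$, because $(z\circ i)_*[N]$ has mass $O(r^{2q+2})$ in balls of radius $r$. By (2.3) it is independent of $z$.

**Proposition 3.3.** *In either case, let $g:Y\to\mathcal X$ be a holomorphic map from a compact manifold. There is a profile on $Y$ with Lelong function $f(x)=\nu(T,g(x))$.*

*Proof.* **The kernel.** We use the gluing of [DP]. Cover $g(Y)$ by finitely many open sets $U_\alpha$ with embeddings $z_\alpha$. Choose smooth functions $\chi_\alpha$ supported in $g^{-1}(U_\alpha)$ with $\sum\chi_\alpha^2=1$. Near the compact set $\Gamma=\{g(x)=i(y)\}\subset Y\times N$, put
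$$\rho_\alpha=|z_\alpha(g(x))-z_\alpha(i(y))|^2,\qquad\rho=\sum\chi_\alpha(x)^2\rho_\alpha,\qquad\varphi_\varepsilon=\tfrac12\log(\rho+|w|^2+\varepsilon)-1.$$
Here $0\le\varepsilon\le1$ and $\rho\le1$, so $\varphi_\varepsilon<0$.

Local embeddings are bi-Lipschitz equivalent, so $\rho_\alpha\le C\rho$ for $x\in\operatorname{supp}\chi_\alpha$. The inequalities
$$dd^c\log\sum e^{u_\alpha}\ge\frac{\sum e^{u_\alpha}dd^cu_\alpha}{\sum e^{u_\alpha}},\qquad\chi_\alpha^2\,dd^c\log\chi_\alpha^2\ge-C\omega$$
then give $dd^c\varphi_\varepsilon\ge-C\omega$, uniformly in $\varepsilon$. It matters that this error term is pulled back from $Y$. Cauchy–Schwarz also gives
$$dd^c\rho\ge\tfrac14\sum\chi_\alpha^2\,dd^c|z_\alpha\circ i|^2-C\omega.$$

Choose cutoffs $\chi,\chi'$ on $Y\times N$, equal to $1$ near $\Gamma$ and with small compact supports, such that $\chi=1$ near $\operatorname{supp}\chi'$. Put $\Phi_\varepsilon=\chi\varphi_\varepsilon$ and $\mathbf T=T+\lambda\,dd^c(\chi\rho)$. Take $\lambda=0$ in case (a) and $\lambda$ large in case (b). Then $\mathbf T+\lambda C\omega\ge0$ near $\operatorname{supp}\chi'$. Let $T_x$ be the restriction of $\mathbf T$ to $\{x\}\times N$.

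**The form.** Let $\mathrm{pr}$ be the projection forgetting $N$, and define
$$\sigma_\varepsilon=\mathrm{pr}_*\big((d^c\Phi_\varepsilon\wedge\mathbf T-\Phi_\varepsilon\,d^c\mathbf T)\wedge(dd^c\Phi_\varepsilon)^q\big).$$
Its coefficients are pairings of fixed currents on $N$ with test forms depending smoothly on the parameters. So $\sigma_\varepsilon$ is smooth when $(w,\varepsilon)\ne(0,0)$, and the first derivatives of $\sigma_0$ are $O(|w|^{-M})$ for some $M$. The terms $d^c\Phi_\varepsilon\wedge d\mathbf T+d\Phi_\varepsilon\wedge d^c\mathbf T$ contribute only bidegrees $(2,0)$ and $(0,2)$ to $d\sigma_\varepsilon$. Hence
$$(d\sigma_\varepsilon)^{1,1}=\mathrm{pr}_*\big(\mathbf T\wedge(dd^c\Phi_\varepsilon)^{q+1}-\Phi_\varepsilon\,dd^cT\wedge(dd^c\Phi_\varepsilon)^q\big).$$

**The lower bound.** Split this integral using $\chi'$ and $1-\chi'$. The second part is bounded on $Y\times\bar{\mathbb D}$, uniformly in $\varepsilon$. The first part becomes positive if we add $C\omega$ to $dd^c\varphi_\varepsilon$ and $\lambda C\omega$ to $\mathbf T$. Terms containing $\omega^2$ push forward to zero for degree reasons. So this addition changes the first part by $b\,\omega$, where
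$$0\le b(x,w)\le C\int_N\chi'\big(M_{T_x}(\varphi_\varepsilon)+\lambda(dd^c\varphi_\varepsilon)^{q+1}\big),$$
with $x,w$ fixed in the integral. The same integral with $\Phi_\varepsilon$ and without $\chi'$ vanishes by (2.1), and its $(1-\chi')$-part is bounded. Thus $b$ is uniformly bounded.

For large $C$, the forms $\sigma_\varepsilon+C\,d^c|w|^2$ therefore satisfy the first inequality of (3.1), uniformly in $\varepsilon$. Put $\sigma=\sigma_0+C\,d^c|w|^2$. It is rotation invariant, and subtracting an invariant exact form removes its $dt$-component.

**The density.** Regard $T_x$ as a current of bidimension $(q+1,q+1)$ on $N\times\mathbb C$. Stokes' theorem on $\{|w|<e^t\}$ gives
$$0\le m(x,t)-\lim_{\varepsilon\to0}\int_{N\times\{|w|<e^t\}}\chi'\,M_{T_x}\big(\varphi_\varepsilon(x,\cdot)\big)\le Ce^{2t}.\tag{3.3}$$
So $m\ge0$, and $\sigma$ is a profile. By (2.2), $f(x)=\nu(T_x,\varphi_0(x,\cdot))$. By (2.3), we may replace this weight by $\frac12\log(\rho_\alpha+|w|^2)$. Finally, taking a product with $\mathbb C$ preserves Lelong numbers, by Fubini's theorem for the trace measure. Hence $f(x)=\nu(T,g(x))$. ∎

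### 3.3 From profiles to currents

Let $n=\dim Y$. From now on we identify $Y$ with $Y\times\{0\}$.

**Lemma 3.4.** *Suppose that $\sigma$ is regular off a closed set $K$ of Lebesgue measure zero.*

1. *The form $\Theta$ is locally integrable on $Y\times\mathbb D$, and $\Theta_j\to\Theta$ weakly.*
2. *Let $V\subset Y$ be compact analytic. Let $\pi:N\to Y\times\mathbb D$ be a proper modification, with $N$ smooth, which is an isomorphism outside $V$ and such that $\pi^{-1}(V)$ is a divisor. Then the almost everywhere defined form $\pi^*\Theta$ is locally integrable and $dd^c$-closed.*

*Proof.* We treat both parts together, taking $\pi=\mathrm{id}$ and $V=\emptyset$ for the first.

At any point of $N$, choose coordinates in which no axis lies in the hypersurface $\{w\circ\pi=0\}$. Suitable discs parallel to each axis have boundaries in a compact set missing this hypersurface. Stokes' theorem on these discs, together with $\Theta_j\ge-C\omega$, bounds the mass of $\pi^*\Theta_j$ locally.

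Any weak limit $S$ is $dd^c$-closed, and locally $S+C\beta\ge0$. It equals $\pi^*\Theta$ off $\pi^{-1}(K\cup V)$. By (F1), it has no mass on the $\mathcal H^{2n}$-null set $\pi^{-1}(K\setminus V)$. By (F2), its part on the compact divisor $\pi^{-1}(V)$ is a combination of the components with **constant** coefficients, and so is closed. The rest of $S$ is $\pi^*\Theta$. ∎

**Lemma 3.5.** *Let $\sigma$ be a profile near a compact set $L\subset\mathbb C^n$. There is $\kappa>0$, depending only on $n$ and $M$, for which the following holds for $x\in L$ and $t\ll0$.*

*Let $B_t\subset\mathbb C^n_y\times\mathbb C_w\times\mathbb C_{w'}$ be the ball of centre $(x,0,0)$ and radius $e^{t/8}$. Let $S$ be a positive $dd^c$-closed $(1,1)$-current in the variables $(y,w)$ that dominates a weak limit of the $\Theta_j$ on $B_t$. Let $u$ be smooth and psh near $\bar B_t$, with $u\ge t/6$ on $\partial B_t$ and $u\le2t/3$ on the concentric ball of radius $2e^t$. Then*
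$$\int_{B_t}S\wedge(dd^cu)^{n+1}\ge\kappa\,(m(x,t)-Ce^t).$$
*In particular, $\nu(S,(x,0))\ge\kappa f(x)$.*

*Proof.* Put $r=e^{(M+1)t}$ and
$$v=\frac t2+\frac1{8(M+1)}\log\Big(1+\frac{|y-x|^2}{r^2}+\frac{|w|^2+|w'|^2}{e^{2t}}\Big).$$
On $\partial B_t$ we have $v\le t/4+1<u-1$. On $Q=\{|y-x|\le r,\ |w|,|w'|\le e^t\}$ we have $v\ge t/2>u+1$. Apply (2.1) to $u$ and a regularized maximum of $u$ and $v$. We get
$$\int_{B_t}S\wedge(dd^cu)^{n+1}\ge\int_QS\wedge(dd^cv)^{n+1}\ge\frac{\kappa}{r^{2n}}\int_{|y-x|\le r,\ |w|\le e^t}S\wedge\beta_y^n.$$
For large $j$, the integral of $\Theta_j$ over $\{y\}\times\{|w|\le e^t\}$ is $m(y,t)$. By (3.1), this is at least $m(x,t)-Ce^t$ when $|y-x|\le r$. This proves the inequality.

For the last assertion, take for $u$ a smoothing of the logarithm of the distance to the centre, and let $t\to-\infty$. ∎

## 4. The top-dimensional part of a level set

**Lemma 4.1.** *Let $\Omega$ be a bounded open subset of an affine subspace of codimension $k<n$ in $\mathbb C^n$. Let $\sigma$ be a profile near $\bar\Omega$, with $f<c$ on $\partial\Omega$.*

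1. *The sets $\gamma(\Omega)\cap\{f\ge c\}$ are finite, of uniformly bounded cardinality, for affine maps $\gamma$ near the identity.*
2. *Near each point of $\Omega$, we have $\dim_H\{f\ge c\}\le2k$.*

*Proof.* (1) Choose $\max_{\partial\Omega}f<\delta<c$. Cut at $\delta$, and pull back by $\gamma|_\Omega$ to get a profile $\sigma_\gamma$. All the $\sigma_\gamma$ are regular off one compact set $K\subset\Omega$. Choose a cutoff $\chi$ on $\Omega\times\mathbb D$ equal to $1$ near $K$. For a fixed $\Lambda$ and all large $j$,
$$\Lambda\beta+\big(d(\chi\sigma_\gamma^{-j})\big)^{1,1}\ge0\tag{4.1}$$
on a ball of dimension $p=n-k+1$ containing $\bar\Omega\times\bar{\mathbb D}$.

Suppose that $f\circ\gamma\ge c$ at $\ell$ points. Apply Lemma 2.1 to their ideal and Lemma 3.5 at each of them. This gives $\kappa F_\delta(c)\,\ell\le C\ell^{1-1/p}$, so $\ell$ is bounded.

(2) We may assume $k\ge1$. Let $E$ be the part of $\{f\ge c\}$ in a small closed ball around the given point. By (1), there is a bounded open set $\mathcal P$ of linear maps $\mathbb C^n\to\mathbb C^k$ whose fibres meet $E$ in at most $\ell$ points. We use the energy method for projections [M, Thm. 9.7]. Below, $|\cdot|$ applied to a set is Lebesgue measure.

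If $\dim_HE>2k$, Frostman's lemma gives a probability measure $\mu$ on $E$ with $\mu(B_r)\le Cr^a$ for some $a>2k$. We have $|\{P\in\mathcal P:|Pv|\le\varepsilon\}|\le C(\varepsilon/|v|)^{2k}$. So every dyadic cube $Q$ of side $r$ satisfies
$$\int_{\mathcal P}\|P_*(\mu|_Q)\|_{L^2}^2\,dP\le C\iint_{Q\times Q}\frac{d\mu(x)\,d\mu(y)}{|x-y|^{2k}}\le Cr^{a-2k}\mu(Q).$$
Cauchy–Schwarz gives $\int_{\mathcal P}|P(E\cap Q)|\,dP\ge C^{-1}r^{2k-a}\mu(Q)$. But $\sum_Q|P(E\cap Q)|\le\ell\,|P(E)|\le C$. Summing over $Q$ and letting $r\to0$ gives a contradiction. ∎

By §3.1, Lemma 4.1 also applies to $f+\phi$ for any pluriharmonic $\phi$.

**Proposition 4.2.** *Let $\sigma$ be a profile on a compact manifold $Z$ of dimension $n$. Suppose that $\dim_H\{f>0\}\le2k$, where $0\le k\le n$.*

1. *For $c>0$, the set $\{f\ge c\}$ contains only finitely many irreducible $k$-dimensional analytic subsets of $Z$.*
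2. *For $c\ge0$, if $\{f>c\}$ contains no such subset, then $\dim_H\{f>c\}\le2k-2$.*

*Proof.* (1) Cover $Z$ by finitely many boxes for $\{f\ge c\}$. Each subset in question that meets a box is a branched covering of its base. Distinct subsets have disjoint generic fibres. Lemma 4.1 bounds their number. The case $k=n$ is trivial.

(2) The case $k=0$ is trivial, so let $k\ge1$. Call a set *small* if its Hausdorff dimension is at most $2k-2$. Suppose that $\{f>c\}$ is not small, and put
$$\mu=\inf\{a:\{f\ge a\}\text{ is small}\}.$$
Then $\{f>\mu\}$ is small, so $\mu>c$.

Let $W$ be the set of $x$ such that $U\cap\{f\ge a\}$ is not small, for every neighbourhood $U$ of $x$ and every $a<\mu$. It is closed and contained in $\{f\ge\mu\}$. It is nonempty because $Z$ is compact. The set
$$\Sigma=\{f>\mu\}\cup(\{f\ge\mu\}\setminus W)$$
is small. It suffices to show that $W$ is analytic of pure dimension $k$. Take a box $\Delta\times\Omega$ for $\{f\ge\mu\}$, centred at a point $(0,0)\in W$. Let $\Sigma'\subset\Delta$ be the projection of the part of $\Sigma$ in the box.

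**Step 1: $W$ projects onto $\Delta$.** Otherwise an open set of fibres misses $W$, and one of these also misses $\Sigma$. By semicontinuity, there are a nonempty open set $O\subset\Delta$ and $a<\mu$ with
$$f\le a\quad\text{on }(O\times\bar\Omega)\cup(\bar\Delta\times\partial\Omega).$$
The union of the rotations $e^{i\theta}\Sigma'$ has dimension at most $2k-1$. So there is a linear disc $D\Subset\Delta$ centred at $0$ whose boundary meets $O$ and misses $\Sigma'$. In particular $f\le\mu$ on $\partial D\times\bar\Omega$.

We can therefore choose a harmonic polynomial $h\ge a$ on $\bar D$ with $h\ge f$ on $\partial D\times\bar\Omega$ and $h(0)<\mu$. Then $f-h\le0$ on $\partial(D\times\Omega)$. By Lemma 4.1(1), the set $\{f\ge h+\varepsilon\}$ is finite in $D\times\Omega$ for each $\varepsilon>0$.

Hence there are a smaller disc $D'\ni0$ and $a'<\mu$ with $f<a'$ on $\partial(D'\times\Omega)$. Lemma 4.1(2), in codimension $k-1$, shows that $\{f\ge a'\}$ is small near $(0,0)$. This contradicts $(0,0)\in W$.

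If $k=n$, Step 1 says that $W$ is open, and we are done. Otherwise the fibres of $\{f\ge\mu\}$ have bounded cardinality, by Lemma 4.1. So every point of $W$ in the box is the centre of arbitrarily small boxes in the same coordinates. By Step 1, the proper map $W\cap(\Delta\times\Omega)\to\Delta$ is open. Thus the set $G\subset\Delta$ where its fibres have maximal cardinality is open, and locally over $G$ the set $W$ is a disjoint union of continuous graphs $y=g_i(z)$.

**Step 2: the graphs are holomorphic.** Work in a box in which $W$ is a single graph $y=g(z)$. Let $D$ be an affine disc whose boundary misses $\Sigma'$. Almost every small translate of any disc has this property. On $\partial(D\times\Omega)$ we have $f\le\mu$, with equality only on the graph.

Let $\phi$ be pluriharmonic, and negative on the graph over $\partial D$. Then $f+\varepsilon\phi<\mu$ on $\partial(D\times\Omega)$ for small $\varepsilon>0$. So $\{f+\varepsilon\phi\ge\mu\}$ is finite in $D\times\Omega$. Since $f\ge\mu$ on the graph, continuity gives $\phi\le0$ on the graph over $D$.

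Apply this to $\phi=\pm\operatorname{Re}P(z,y)-h(z)$, with $P$ a polynomial and $h$ a harmonic polynomial on $D$. It follows that $P(z,g(z))$ is harmonic on $D$, and by continuity on all affine discs. If $\zeta$ is a coordinate on a disc, both $g$ and $\zeta g$ are harmonic, so $\partial g/\partial\bar\zeta=0$.

**Step 3: extension.** This is the classical discriminant argument. Choose a linear form $l$ separating one fibre over $G$. The function $\prod_{i\ne j}(l(g_i)-l(g_j))$ is holomorphic on $G$ and tends to zero at $\Delta\cap\partial G$. By Radó's theorem, $\Delta\setminus G$ lies in a proper analytic set.

The bounded symmetric polynomials in the $g_i$ therefore extend holomorphically to $\Delta$. So the closure of $W|_G$ is analytic of pure dimension $k$. By openness of the projection, this closure is $W$ in the box. ∎

## 5. Removing a subvariety

On a compact manifold put $d_D=\min(1,\operatorname{dist}(\cdot,D))$, with $d_\emptyset=1$. Given a profile, say that $D$ *carries the level $c$ over $A$* if there are $\alpha>0$ and $t_0<0$ such that
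$$x\in A,\quad t\le t_0,\quad m(x,t)\ge c\quad\Longrightarrow\quad d_D(x)\le e^{\alpha t}.$$
We will prove the following statement by induction on $n$.

> **$(S_n)$** Consider a profile on a compact manifold, an analytic subset $A$ of dimension at most $n$, and $c>0$. Then $A_c=A\cap\{f\ge c\}$ is analytic, and it carries every level $c'>c$ over $A$.

Statement $(S_0)$ is clear. In this section we assume $(S_{n-1})$ and fix a compact connected manifold $Z$ of dimension $n\ge1$.

Let $V\subset Z$ be irreducible analytic of dimension $k<n$. In the next two lemmas, $\sigma$ is a profile on $Z$ that is regular off a compact set $K\supset V$ with $\dim_HK\le2k$.

To a coherent ideal $\mathfrak b$ on $Z\times\mathbb D$ with zero set $V$ we attach:

* its blow-up $\pi:\mathcal X\to Z\times\mathbb D$, which may be singular;
* a resolution $i:N\to\mathcal X$, and a resolution $g:Y\to\mathcal X$ of the strict transform of $Z$, both changing nothing outside $\pi^{-1}(V)$;
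* the preimage $E\subset Y$ of $V$, which has dimension at most $n-1$.

By Lemma 3.4, the pull-back of $\Theta$ to $N$ is in case (b) of Proposition 3.3. We obtain a profile on $Y$, with density $m'$ and Lelong function $f'$. By $(S_{n-1})$, the set $E_\eta=E\cap\{f'\ge\eta\}$ is analytic.

**Lemma 5.1.** *For every $\eta>0$ there is an ideal $\mathfrak b$ for which $E_\eta$ does not project onto $V$.*

*Proof.* Suppose not. Start with $\mathfrak b_0=I_V$. Given $\mathfrak b_j$, let $H_j=g(E_\eta)$. This is a compact analytic subset of the blow-up $\mathcal X_j$, and it projects onto $V$. Write $\mathcal O(1)=\mathfrak b_j\mathcal O_{\mathcal X_j}$ and put
$$\mathfrak b_{j+1}=\ker\big(\mathfrak b_j\to\pi_*(\mathcal O(1)|_{H_j})\big).$$
This ideal is coherent, and $I_V\mathfrak b_j\subset\mathfrak b_{j+1}\subset\mathfrak b_j$. We will show that on transversal slices the weighted Lelong numbers grow linearly in the colength.

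**Step 1: slices.** Take a box $\Delta\times\Omega$ for $K$ centred on $V$. Let $z$ be the coordinate on $\Delta$, and $y$ the coordinate on $\Omega\times\mathbb D\subset\mathbb C^p$, where $p=n-k+1$. For large $\Lambda$, let $T=\Theta+\Lambda\beta\ge0$. Let $T_z$ be the restriction of this form to the slice over $z$.

For almost every $z$, the slice $K_z$ has measure zero in $\Omega$. By Lemma 3.4(1), $T_z$ then agrees near $K_z$ with a limit of the forms (4.1). Lemma 2.1 gives
$$\nu(T_z,\mathfrak a)\le C\ell^{1-1/p}\tag{5.1}$$
for all ideals $\mathfrak a$ of colength $\ell$ with zeros in $K_z$. The constant $C$ is independent of $z$.

Choose an unramified sheet of $V$ over an open set $U\subset\Delta$. Translate $y$ so that this sheet is $U\times\{0\}$. From now on we work near it.

**Step 2: colengths.** Fix $J$. We shrink $U$ successively for $j=0,\dots,J-1$ as follows. Generators $g_1,\dots,g_r$ of $\mathfrak b_j$ embed $\mathcal X_j$ locally in $U\times\mathbb C^p\times\mathbb P^{r-1}$. By generic smoothness, applied to a stratification of $H_j$, we may assume that each point of $H_j$ over $U$ lies on a local holomorphic section.

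Shrink $U$ around a point where the linear span of the fibre of $H_j$ has maximal dimension. We obtain sections $e_1,\dots,e_d$ of $H_j$, with $d=d_j\ge1$, that form a basis of this span over every $z\in U$. After a linear change of generators depending holomorphically on $z$, they are the first $d$ coordinate points. Then
$$\mathfrak b_{j+1}=I_V\mathfrak b_j+(g_{d+1},\dots,g_r).\tag{5.2}$$
Let $\mathfrak a_j$ be the germ at $y=0$ of the restriction of $\mathfrak b_j$ to the slice over $z$. By (5.2), $\mathfrak a_J$ has colength at most $1+\sum_{j<J}d_j$.

**Step 3: Lelong numbers of slices.** Let $T'$ and $T'_z$ be the currents obtained by lifting the forms $T$ and $T_z$ to the graph of $[g_1:\dots:g_r]$. By Lemma 3.4(2), they are positive and $dd^c$-closed, the latter for almost every $z$. We claim that
$$\nu(T_z',(0,e_i))\ge2^{-n}\eta\quad\text{for almost every }z\in U.\tag{5.3}$$

Use coordinates $(z,\zeta)$ in which the section $e_i$ is $\{\zeta=0\}$. The Lelong number of $T'$ at each point $(z_0,0)$ is at least $\eta$. Apply (F1) in the coordinates $(\lambda(z-z_0),\zeta)$. For small $R$ this gives
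$$\int_{|z-z_0|<R/\lambda,\ |\zeta|<R}T'\wedge(\lambda^2\beta_z+\beta_\zeta)^n\ge\eta R^{2n}.$$
Integrate over $z_0$ in a closed ball $D\subset U$, and let $\lambda\to\infty$. Only the term containing $\beta_z^k$ survives:
$$\binom nk\int_{z\in D,\ |\zeta|<R}T'\wedge\beta_z^k\wedge\beta_\zeta^{p-1}\ge\eta R^{2p-2}\int_D\beta_z^k.$$
Since $T'$ is given by an integrable form on the graph, Fubini's theorem applies. As $D$ is arbitrary, $\nu(T'_z,(0,e_i),R)\ge2^{-n}\eta$ for almost every $z$. Letting $R\to0$ along a sequence proves (5.3).

**Step 4: growth.** Fix $z$ for which (5.1) holds and Step 3 applies for all $j<J$. On its slice put
$$\psi=\log|\mathfrak a_j|,\qquad\psi'=\tfrac14\log\Big({\sum}'|g_hg_l|^2+|y|^2|\mathfrak a_j|^4\Big),$$
where the sum omits the pairs $h=l\le d$. By (5.2), $\log|\mathfrak a_{j+1}|\le\psi'+O(1)$.

The difference $\psi'-\psi$ is the restriction to the graph of
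$$u=\tfrac14\log\Big({\sum}'|X_hX_l|^2/|X|^4+|y|^2\Big),\qquad(y,[X])\in\mathbb C^p\times\mathbb P^{r-1}.$$
This function is smooth except at the points $(0,e_i)$. Near each of them it is $\frac12\log\operatorname{dist}(\cdot,(0,e_i))+O(1)$.

Let $v=\chi(y)u$, where $\chi$ is a cutoff equal to $1$ near $0$. Let $\tilde v$ be smooth and equal to $v$ outside small neighbourhoods of these points. Let $\omega_0$ be the Fubini–Study form, which restricts to $dd^c\psi$ on the graph. The current $T'_z$ has no mass on $\{y=0\}$, so (2.1)–(2.3) give
$$\begin{aligned}\nu(T_z,\psi')-\nu(T_z,\psi)&=\int_{y\ne0}T_z'\wedge\big(\omega_0^{p-1}-(\omega_0+dd^cv)^{p-1}\big)\\&=\int_{y\ne0}T_z'\wedge\big((\omega_0+dd^c\tilde v)^{p-1}-(\omega_0+dd^cv)^{p-1}\big)\\&=2^{1-p}\sum_{i=1}^d\nu(T_z',(0,e_i)).\end{aligned}$$
Thus $\nu(T_z,\mathfrak a_{j+1})\ge\nu(T_z,\mathfrak a_j)+4^{-n}\eta\,d_j$. Together with (5.1), this yields
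$$4^{-n}\eta\sum_{j<J}d_j\le C\Big(1+\sum_{j<J}d_j\Big)^{1-1/p}.$$
Since $C$ is independent of $J$ and $d_j\ge1$, this fails for large $J$. ∎

**Lemma 5.2.** *For every $\varepsilon>0$ there are a proper analytic subset $V'\subset V$ and constants $a,b,\alpha>0$ and $t_0<0$ such that*
$$t\le t_0,\quad e^{\alpha t}<d_V(x)<a\,d_{V'}(x)^b\quad\Longrightarrow\quad m(x,t)<\varepsilon.$$

*Proof.* Take $\kappa$ from Lemma 3.5 for a finite atlas of $Z$. Apply Lemma 5.1 with $\eta=\kappa\varepsilon/4$, and let $V'$ be the image of $E_\eta$. Locally on $Z$ we have $|\mathfrak b|\ge C^{-1}d_V^{\,l}$ for some $l\ge1$. Put $\alpha=1/(16l)$.

Suppose that $m(x,t)\ge\varepsilon$, that $t\ll0$, and that $d:=d_V(x)>e^{\alpha t}$. We must show that $d\ge a\,d_{V'}(x)^b$. Since we may decrease $a$, we can assume that $d$ is small. We regard $x$ also as a point of $Y$.

We have $|\mathfrak b|(x)\ge C^{-1}e^{t/16}$. So the ball of radius $e^{t/8}$ around $(x,0)$ in $Z\times\mathbb D$ misses $V$. For $y$ in this ball, the function $\rho$ used to construct $m'$ satisfies
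$$C^{-1}|y-(x,0)|\le\sqrt{\rho(x,y)}\le Ce^{-t/16}|y-(x,0)|.$$
In particular $\chi'=1$ there, and the positive current $T_x=\Theta+\lambda\,dd^c_y\rho$ dominates $\Theta$.

For small $\varepsilon'>0$, the function $u=\varphi_{\varepsilon'}(x,\cdot)$ satisfies the hypotheses of Lemma 3.5, with $w'$ the disc variable of the new profile. By (3.3),
$$m'(x,t/8)\ge\kappa\varepsilon/2.$$

By the Łojasiewicz inequality, there is $e\in E$ with $\operatorname{dist}_Y(x,e)\le Cd^{\gamma}$, for a fixed $\gamma>0$. Let $M'$ be the exponent in (3.1) for $m'$, and put $t'=\min(1,\gamma/(2M'))\log d$. Then $t'\ge t/8$. Monotonicity and the derivative bound give
$$m'(e,t')\ge\kappa\varepsilon/2-Cd^{\gamma/2}\ge\kappa\varepsilon/3>\eta.$$
By $(S_{n-1})$, $d_{E_\eta}(e)$ is at most a fixed positive power of $d$. Projecting to $Z$ gives $d_{V'}(x)\le Cd^{1/b}$ for a fixed $b$, as required. ∎

**Proposition 5.3.** *Let $\sigma$ be any profile on $Z$ with $\dim_H\{f>0\}\le2k$, where $k=\dim V<n$, and let $\varepsilon>0$. There are a profile $\tilde\sigma$ on $Z$ and $\alpha>0$ such that:*

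1. *$\tilde f\le f$, and $\tilde f$ vanishes at some point of $V$;*
2. *$\tilde m(x,t)\ge m(x,t)-4\varepsilon$ whenever $t\ll0$ and $d_V(x)>e^{\alpha t}$.*

*Proof.* Cut $\sigma$ at $\varepsilon$ to get $\sigma_1$. It is regular off $K=\{f\ge\varepsilon\}\cup V$, so Lemma 5.2 applies to it. Take $V',a,b,\alpha,t_0$ from that lemma. Cut $\sigma_1$ at $\varepsilon$ again to get $\sigma_2$, whose density satisfies $m-4\varepsilon\le m_2\le m$.

Glue local generators of $I_{V'}$ into a smooth function $\rho'=\sum\chi_j^2|I_{V'}|^2$, scaled so that $\rho'\le d_{V'}^2$. Take $\rho'=1$ if $V'$ is empty. As in Proposition 3.3, $dd^c\log\rho'\ge-C\omega$. For large $L$, the function $\psi=L(\log\rho'-1)$ satisfies the hypotheses of Lemma 3.2 on $Z\setminus V'$, and
$$\psi+1\le t_0,\qquad e^{\alpha(\psi+1)}\le\tfrac a2\,d_{V'}^{\,b}.$$

Cover $Z\setminus V'$ by the two open sets
$$G=\{d_V<a\,d_{V'}^{\,b}\},\qquad G'=\{d_V>\tfrac a2\,d_{V'}^{\,b}\}.$$
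On $G\cap G'$, Lemma 5.2 gives $m_1<\varepsilon$ for all $t\le\psi+1$. In this range, $\sigma_2$ has zero density and is independent of $t$. Hence $\sigma_2^\psi=\sigma_2$ over $G\cap G'$.

Define $\tilde\sigma=\sigma_2^\psi$ over $G$ and $\tilde\sigma=\sigma_2$ elsewhere. Near a point $(x,t)$ with $x\in V'$ we have $t>\psi+1$, so $\tilde\sigma=\sigma_2$ there too. Thus $\tilde\sigma$ is smooth, and it is a profile by the uniformity in Lemma 3.2.

Its Lelong function is zero on $G\supset V\setminus V'$ and equals $f_2$ elsewhere. This proves (1). Outside $G$ we have $\tilde m=m_2$. Inside $G$ we have $m_2=0\le\tilde m$ when $t\le t_0$ and $d_V>e^{\alpha t}$. This proves (2). ∎

## 6. Proofs of the main results

**Proposition 6.1.** *Statement $(S_n)$ holds for every $n$.*

*Proof.* Assume $(S_{n-1})$, and let $Z$ be a compact connected manifold of dimension $n$.

**Claim.** *If a profile on $Z$ satisfies $\dim_H\{f>0\}\le2k$ with $-1\le k<n$, then each level $c>0$ is carried over $Z$ by a proper analytic subset.*

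We use induction on $k$. For $k=-1$ we have $f=0$. Then $m\to0$ uniformly by Dini's theorem, and the empty set works.

Let $k\ge0$. By Proposition 4.2(1), the set $\{f\ge c/5\}$ contains finitely many irreducible $k$-dimensional analytic sets $V_1,\dots,V_l$. Apply Proposition 5.3 to each in turn, with total loss at most $c/5$. We obtain a profile with $\tilde f\le f$, such that $\tilde f$ has a zero on each $V_i$. It satisfies
$$\tilde m\ge m-c/5\quad\text{when }t\ll0\text{ and }d_{\bigcup V_i}>e^{\alpha t}.$$

The set $\{\tilde f>c/5\}$ contains no $k$-dimensional analytic subset of $Z$. By Proposition 4.2(2), its Hausdorff dimension is at most $2k-2$. So the induction hypothesis applies to $\tilde\sigma$ cut at $c/5$. Let $D$ be a proper analytic set carrying the level $2c/5$ of that profile. Then $D\cup\bigcup V_i$ carries the level $c$ of $\sigma$. This proves the claim.

We now prove $(S_n)$. We may assume that $A$ is irreducible of dimension $n$ and that $A_c\ne A$. Choose $0<\delta<c$ with $f<\delta$ at some point of $A$. Pull the profile back to a resolution $Z\to A$, and cut it at $\delta$.

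The resulting Lelong function has a zero. By Proposition 4.2(2) with $k=n$, the set where it is positive has Hausdorff dimension at most $2n-2$. Apply the claim at level $F_\delta(c)$ and project to $A$. We obtain an analytic set $D\subset A$, of dimension less than $n$, that carries the level $c$ of the original profile over $A$. In particular $A_c=D_c$, which is analytic by $(S_{n-1})$.

Finally, let $x\in A$ and $m(x,t)\ge c'>c$, with $t\ll0$. Choose $x'\in D$ at distance at most $e^{\alpha t}$ from $x$, and put $t'=\min(1,\alpha/(2M))\,t$. Then
$$m(x',t')\ge c'-Ce^{\alpha t/2}\ge(c+c')/2.$$
By $(S_{n-1})$, $d_{D_c}(x')\le e^{\alpha't'}$ for a fixed $\alpha'>0$. So $A_c$ carries the level $c'$ over $A$. ∎

**Proof of Theorem B.** If $q=0$, then $T$ is a measure and $A\cap E_c(T)$ is finite. Otherwise, let $g:Y\to A\subset X$ be a resolution. Proposition 3.3 gives a profile on $Y$ with Lelong function $f=\nu(T,g(\cdot))$. By Proposition 6.1, $\{f\ge c\}$ is analytic. So is its image $A\cap E_c(T)$. ∎

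**Proof of Theorem A.** Theorem B with $A=X$ gives analyticity. By (F1), $\mathcal H^{2q}(E_c(T))<\infty$, so the dimension is at most $q$.

Let the $V_i$ be the distinct $q$-dimensional irreducible components of the sets $E_{1/j}(T)$, $j\ge1$. By (F1) and (F2), $\mathbf 1_{V_i}T=\lambda_i[V_i]$ with $\lambda_i>0$, and $T$ has no mass on their pairwise intersections. Therefore
$$T_0=T-\sum\lambda_i[V_i]=\mathbf 1_{X\setminus\bigcup V_i}\,T$$
is positive, and $dd^cT_0=dd^cT$. By the first part, $E_c(T_0)$ is analytic. A $q$-dimensional component of it would be one of the $V_i$, and $T_0$ would charge it by (F1). This is impossible. ∎

**Proof of Corollary C.** The set $\{\nu(T_0,\cdot)>0\}$ is $\mathcal H^{2q}$-null, so $T_0$ does not charge it. Elsewhere the trace measure of $T_0$ has zero $2q$-dimensional density. By the density theorem, $T_0$ charges no set of finite $\mathcal H^{2q}$-measure. Hence $T_0=0$. ∎

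## 7. Failure of the local statement

As noted in [DNN], a nonconstant pluriharmonic multiple of $[V]$ shows that $E_c(T)$ need not be locally analytic. In that example $E_c(T)$ still lies in $V$. Even this weaker property can fail.

On $\mathbb C\times\mathbb D$, put $z_j=2^{-j}$ and $r_j=e^{-2^j}$ for $j\ge1$. Define
$$h(z)=4+\sum_j2^{-j}\log\max(|z-z_j|,r_j),\qquad L_{j,\theta}=\{z=z_j+e^{i\theta}(r_j-w)\}.$$
Each term of the sum is at least $-1$, and the discs $\{|z-z_j|<2^{-j-2}\}$ are disjoint. Hence $h\ge3-4\log2>0$. So the current
$$T=h\,[w=0]+\sum_j2^{-j}\int_0^{2\pi}(-\log|w|)\,[L_{j,\theta}]\,\frac{d\theta}{2\pi}$$
is positive. Let $\mu_j$ be the uniform probability measure on the circle $\{|z-z_j|=r_j,\ w=0\}$. The two terms of $T$ have $dd^c$ equal to $\sum2^{-j}\mu_j$ and $-\sum2^{-j}\mu_j$. Thus $dd^cT=0$.

Every line $L_{j,\theta}$ passes through $(z_j,r_j)$, so $\nu(T,(z_j,r_j))\ge2^{-j}|\log r_j|=1$.

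A nonzero holomorphic germ at the origin has the form $w^ag$ with $g(z,0)\not\equiv0$. Since $r_j=o(z_j^b)$ for every $b$, it does not vanish at $(z_j,r_j)$ for large $j$. Hence the germ of $E_1(T)$ at the origin lies in no proper analytic germ.

## References

[AB] L. Alessandrini, G. Bassanelli, *Lelong numbers of positive plurisubharmonic currents*, Results Math. 30 (1996).

[B] G. Bassanelli, *A cut-off theorem for plurisubharmonic currents*, Forum Math. 6 (1994).

[C] U. Cegrell, *The general definition of the complex Monge–Ampère operator*, Ann. Inst. Fourier 54 (2004).

[CT] I. Chiose, M. Toma, *Positive currents on non-Kählerian surfaces*, Math. Res. Lett. 30 (2023).

[D] J.-P. Demailly, *Estimates on Monge–Ampère operators derived from a local algebra inequality*, arXiv:0709.3524.

[DL] T.-C. Dinh, M. G. Lawrence, *Polynomial hulls and positive currents*, Ann. Fac. Sci. Toulouse Math. 12 (2003).

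[DNN] T.-C. Dinh, D.-B. Nguyen, V.-A. Nguyên, *Siu's analyticity theorem for positive pluriharmonic currents*, arXiv:2606.29680.

[DP] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).

[K] C. O. Kiselman, *Attenuating the singularities of plurisubharmonic functions*, Ann. Polon. Math. 60 (1994).

[L] C. Lech, *Note on multiplicities of ideals*, Ark. Mat. 4 (1960).

[M] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[RS] A. Rashkovskii, R. Sigurdsson, *Green functions with singularities along complex spaces*, Internat. J. Math. 16 (2005).

[Sh] B. Shiffman, *On the removal of singularities of analytic sets*, Michigan Math. J. 15 (1968).

[Si] Y.-T. Siu, *Analyticity of sets associated to Lelong numbers and the extension of closed positive currents*, Invent. Math. 27 (1974).

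[Sk] H. Skoda, *Prolongement des courants positifs fermés de masse finie*, Invent. Math. 66 (1982).

[T] V. Tosatti, *Transcendental Morse inequality on Kähler manifolds*, arXiv:2608.30153.

[V] G. Vigny, *Lelong–Skoda transform for compact Kähler manifolds and self-intersection inequalities*, J. Geom. Anal. 19 (2009).
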